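\documentclass[reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\bA}{\mathbf A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tO}{\widetilde O}

\begin{document}

\title{On the fluctuations of the triangle-free process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The triangle-free process offers the pairs of an $n$-element set in random order and keeps each pair unless it would complete a triangle. Its final number of edges is known to first order, by work of Bohman and Keevash and of Fiz Pontiveros, Griffiths and Morris. We determine the fluctuations: this number is asymptotically normal, with variance $(1+o(1))\,n^{3/2}/(4\sqrt{2\log n})$. We also show that every Lipschitz function of the final graph obeys, up to a factor $n^{o(1)}$, the same variance bound as in a binomial random graph of that density.

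The main tool is a typical bounded differences inequality for arbitrary random greedy processes. It replaces independence by a condition on the degrees and the least eigenvalue of the graph of conflicts, and this condition only has to hold with high probability.
\end{abstract}

\section{Introduction}
Many random structures in combinatorics are built greedily: candidate elements are offered in random order, and each is kept unless it violates a constraint. The best known example is the \emph{triangle-free process}, proposed by Bollob\'as and Erd\H os in 1990. Here the candidates are the pairs of $[n]$, and a pair is kept unless it forms a triangle with two pairs kept earlier. Write $G_\infty$ for the resulting maximal triangle-free graph and $M_n$ for its number of edges. Erd\H os, Suen and Winkler~\cite{ESW} determined $M_n$ up to a logarithmic factor, Bohman~\cite{Bohman} determined it up to a constant, and two independent papers then found the leading term.

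\begin{theorem}[\cite{BK,FGM}]\label{thm:known}
With probability tending to one, $M_n=\bigl(\frac1{2\sqrt2}+o(1)\bigr)n^{3/2}\sqrt{\log n}$.
\end{theorem}

Both proofs follow the process until about $n^{3/2+\eps}$ pairs remain available, and then bound the number of further edges. This does not reveal the scale on which $M_n$ varies. The bounded differences method also runs into trouble, because moving one pair in the order can start a long cascade of changed decisions. Warnke~\cite{Warnke} proved a version of that method in which only typical changes matter. He used it to show that the final size of the \emph{reverse} $H$-free process, which has no such cascades, is within a polylogarithmic multiple of $\sqrt\mu$ of its mean $\mu$. He also pointed out that no sharp concentration result was known for the $H$-free process itself. As far as we know, none has been published since, even for triangles.

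\subsection{Central limit theorem and bounded differences}
Our main result identifies the variance and the limiting distribution of $M_n$.

\begin{theorem}[`Central limit theorem']\label{thm:clt}
Set $\nu_n=n^{3/2}/(4\sqrt{2\log n})$. Then $\Var M_n=(1+o(1))\nu_n$, and $(M_n-\EE M_n)/\sqrt{\nu_n}$ converges in distribution to a standard normal variable.
\end{theorem}

Together with Theorem~\ref{thm:known} this gives $\Var M_n\sim\EE M_n/(2\log n)$. So $M_n$ is slightly more concentrated than the number of edges of a binomial random graph of the same density. Our second result makes a similar comparison for all Lipschitz functions.

\begin{theorem}[`Bounded differences for the final graph']\label{thm:lip}
Let $f$ be a function of graphs on $[n]$ that changes by at most $c_z$ when the pair $z$ is added or removed. Then, with $o(1)$ not depending on $f$,
\[
\Var f(G_\infty)\le n^{-1/2+o(1)}\sum_z c_z^2 .
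\]
\end{theorem}

For example, each degree of $G_\infty$ has variance at most $n^{1/2+o(1)}$, and its maximum cut has variance at most $n^{3/2+o(1)}$. By Theorem~\ref{thm:clt} the exponent $-1/2$ is best possible.

\subsection{A typical bounded differences inequality for greedy processes}
Both results rest on a general inequality. Let $\cF$ be a non-empty family of subsets of an $N$-element set that is closed under taking subsets. For $G\in\cF$ let $O(G)=\{x\notin G:G+x\in\cF\}$ be the set of \emph{open} elements. The \emph{greedy process} $(G_t)_{t\ge0}$ starts from the empty set and adds each open element at rate one.

Two open elements $x\ne y$ \emph{conflict} if $G+x+y\notin\cF$. Let $\bA_G$ be the adjacency matrix of this relation on $O(G)$, let $Y_x$ be the degree of $x$, and set
\[
\beta(G)=\max_{x\in O(G)}Y_x-2\lambda_{\min}(\bA_G),
\]
with $\beta(G)=0$ if $O(G)$ is empty. For $x\in O(G)$ write $D_xf(G)=f(G+x)-f(G)$.

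\begin{theorem}[`Typical bounded differences for greedy processes']\label{thm:tbd}
Let $0<t\le1$. Suppose that $h\ge0$ is piecewise continuous and $\PP(\beta(G_s)>h(s))\le\eta$ for every $s\le t$. Set $K=\int_0^t\exp(\int_s^th)\,ds$, and let $f:\cF\to\mathbb R$ take values in an interval of length $b$.
\begin{itemize}
\item[(i)] We have $\Var f(G_t)\le K\bigl(\EE\sum_{x\in O(G_t)}D_xf(G_t)^2+3N^2b^2\eta\bigr)$.
\item[(ii)] Let $w>0$. Suppose that with probability at least $1-\eta$ we have both $\max_x|D_xf(G_t)|\le w$ and $4K\sum_xD_xf(G_t)^2\le w^2$, where $x$ ranges over $O(G_t)$. If $m$ is a median of $f(G_t)$, then for every integer $k\ge1$,
\[
\PP(|f(G_t)-m|\ge2kw)\le2^{1-k}+32KN^2\eta .
\]
\end{itemize}
\end{theorem}

The differences $D_xf$ refer to adding one element at the \emph{end}, so no cascade has to be followed. Suppose that the conflict graph is typically nearly regular and that its least eigenvalue is small compared with its degree. Then $K$ is about the ratio of the number of chosen elements to the number of open ones, and (i) looks like the Efron--Stein inequality for independent choices.

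\subsection{Discussion}

\subsubsection{Outline of the argument}
We stop the triangle-free process when each open pair has about $n^\eps$ conflicts. Up to that time, Theorem~\ref{thm:tbd} and symmetry show that the conflict graph stays nearly regular. Regularity in turn gives the eigenvalue bound needed to apply Theorem~\ref{thm:tbd} a little later. This part does not use the estimates of \cite{BK,FGM}.

After the stopping time, the fate of a pair is decided by a small exploration that rarely meets a cycle. Its cumulants give a conditional central limit theorem, and a computation on a tree gives the conditional variance. That variance is asymptotically $\nu_n$ for \emph{every} small $\eps$. The monotonicity behind Theorem~\ref{thm:tbd} then forces the earlier part of the process to contribute $o(\nu_n)$.

\subsubsection{Related work}
For strictly $2$-balanced $H$, the order of the final size of the $H$-free process follows from the lower bound in~\cite{BKH} and the recent upper bound in~\cite{MaxDeg}. For random triangle removal the leading constant was recently found by OpenAI~\cite{OpenAI}, and Keevash~\cite{Keevash} treated all strictly $k$-balanced $k$-graphs. These are all first-order results. Central limit theorems for greedy algorithms are classical when each element has boundedly many conflicts on average; see \cite{McD,PY}.

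Several of our ingredients have precedents. The computation in Section~\ref{sec:ineq} is a time-dependent relative of the Bochner identity for reversible dynamics~\cite{BCDP}, and a least eigenvalue condition appears for the hard-core model in~\cite{CCCYZ}. The step from (i) to (ii) follows Gromov and Milman~\cite{GM}. Deciding one element by recursive queries goes back to Spencer~\cite{Spencer}; see also \cite{NO,YYI}. Stopping at degree $n^\eps$ and comparing the remainder with a stable system of equations on a tree is, to our knowledge, also the route to the constant for triangle removal in \cite{OpenAI,Keevash}.

We treat only triangles. The same heuristics suggest a central limit theorem with variance $\EE M_n/(2(v_H-2)\log n)$ for every strictly $2$-balanced $H$, but we do not prove this.

\subsection{Organization of the paper}
Section~\ref{sec:ineq} proves Theorem~\ref{thm:tbd}. Sections~\ref{sec:main} and~\ref{sec:final} analyse the two phases of the process, and Section~\ref{sec:end} deduces Theorems~\ref{thm:clt} and~\ref{thm:lip}.

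\section{Proof of the concentration inequality}\label{sec:ineq}
In the setting of Theorem~\ref{thm:tbd}, put
\[
V_s(G)=\EE(f(G_t)\mid G_s=G)\qquad\text{and}\qquad\cE(s)=\EE\sum_{x\in O(G_s)}D_xV_s(G_s)^2 .
\]

\begin{lemma}[`Monotonicity of the energy']\label{lem:energy}
We have $\Var f(G_t)=\int_0^t\cE(s)\,ds$. Moreover, for $s\le s'\le t$,
\[
\cE(s)\le\exp\Bigl(\int_s^{s'}h\Bigr)\bigl(\cE(s')+3N^2b^2\eta\bigr).
\]
\end{lemma}

\begin{proof}
The generator of the process is $\cL=\sum_{y\in O(G)}D_y$, and $\partial_sV_s=-\cL V_s$. Write $U_x=D_xV_s(G)$ and $S_s(G)=\sum_xU_x^2$. Then $(\partial_s+\cL)V_s^2=S_s$, which gives the first claim.

For open $x$, the set $O(G+x)$ consists of the open $y\ne x$ that do not conflict with $x$. For such $y$ put
\[
U_{xy}=V_s(G+x+y)-V_s(G+x)-V_s(G+y)+V_s(G).
\]
With $y$ ranging over $O(G+x)$, we have
\begin{align*}
\partial_sU_x&=\cL V_s(G)-\cL V_s(G+x)=U_x+(\bA_GU)_x-\sum_yU_{xy},\\
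\cL S_s&=\sum_x\Bigl(\sum_y(2U_xU_{xy}+U_{xy}^2)-(1+Y_x)U_x^2\Bigr).
\end{align*}
The terms $U_xU_{xy}$ cancel when these are combined, and so
\[
(\partial_s+\cL)S_s=\sum_{x,y}U_{xy}^2+\sum_x(1-Y_x)U_x^2+2\langle U,\bA_GU\rangle\ge-\beta(G)S_s .
\]
Since always $\beta\le3N$ and $S_s\le Nb^2$, taking expectations gives $\cE'\ge-h\cE-3N^2b^2\eta$. Integrating this proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tbd}]
Part (i) is Lemma~\ref{lem:energy} with $s'=t$. For (ii), let $a\ge m$, and let $\phi$ equal $0$ below $a$, equal $1$ above $a+w$, and be linear in between. Then $\Var\phi(f)\ge\frac12\PP(f\ge a+w)$.

On the typical event of (ii), the sum $\sum_x(D_x\phi(f))^2$ is at most $1/(4K)$, and it vanishes unless $f\ge a-w$. Applying (i) to $\phi(f)$ therefore gives
\[
\PP(f\ge a+w)\le\tfrac12\PP(f\ge a-w)+8KN^2\eta .
\]
Iterate this inequality, and repeat the argument for $-f$.
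\end{proof}

\section{The main phase of the triangle-free process}\label{sec:main}
From now on $(G_t)$ is the greedy process for triangle-free graphs on $[n]$, with $O_t=O(G_t)$, $N=\binom n2$ and $L=\log n$. The integer $R$ is a large absolute constant, and $\eps>0$ is any constant that is small enough in terms of $R$. We assume that $n$ is large. Implicit constants may depend on $R$ and $\eps$, and $\tO$ hides powers of $L$.

\subsection{Regularity of the conflict graph}
For a vertex $u$, let $\Gamma(u)$ be its neighbourhood and let $O(u)$ be the set of $w$ for which $uw$ is open. Put
\[
Y_{u,v}=|O(u)\cap\Gamma(v)|,\qquad X_{uv}=|O(u)\cap O(v)|,\qquad\Lambda=\max_{u\ne v}|\Gamma(u)\cap\Gamma(v)| .
\]
Open pairs $uv$ and $uw$ conflict exactly when $vw$ is an edge, and disjoint pairs never conflict. So an open pair $uv$ has $Y_{u,v}+Y_{v,u}$ conflicts, and two open pairs have at most $\Lambda+4$ common conflicts.

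Let $\PP^{uv}$ refer to the process in which $uv$ is never added. Give each pair an exponential clock, and condition on the clock of $uv$ not having rung. This shows that, for events $\mathcal A$ determined by time $t\le1/2$,
\begin{equation}\label{eq:uv}
\PP(\mathcal A,\ uv\in O_t)\le\PP^{uv}(\mathcal A)\le2\PP(\mathcal A).
\end{equation}
We define the trajectory of the process by its true mean:
\[
d(t)=\EE^{uv}Y_{u,v}(t),\qquad q(t)=\exp\Bigl(-2\int_0^td\Bigr),\qquad p(t)=\int_0^tq,\qquad\sigma(t)=\sqrt n\,q(t).
\]
By symmetry these do not depend on $u$ and $v$. Let $T$ be the first time at which $\sigma=n^\eps$. Set
\[
\delta_t=\max_{uv\in O_t}|Y_{u,v}-d(t)|,\qquad\xi=n^{-\eps/4},\qquad\ell_*=\lceil3/\eps\rceil,\qquad\xi'=\xi^{1/(3\ell_*)},
\]
where the maximum runs over both orders of $u,v$ and is $0$ if no pair is open. Let $\bA_u$ be the adjacency matrix of $G_t[O(u)]$.

\begin{proposition}\label{prop:main}
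We have $T\le\sqrt L\,n^{-\eps}$, and the following hold for every $t\le T$.
\begin{itemize}
\item[(a)] $|d-npq|\le L\xi\sigma$ and $\log(1/q)=np^2+o(1)$.
\item[(b)] Any given $k\le2$ pairs are all open with probability $(1+o(\xi))q^k$. This also holds under $\PP^{uv}$, for pairs other than $uv$.
\item[(c)] With probability at least $1-e^{-L^2}$ we have $\delta_t\le\sigma^{0.55}$, every eigenvalue but the largest of every $\bA_u$ has absolute value at most $\xi'\sigma$, and $\beta(G_t)\le2d+6\xi'\sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $t_0=0$, $t_{j+1}=\min\{T,\,t_j+1/(L\sigma(t_j))\}$ and $\eta_j=n^{10j}e^{-L^3}$. We show by induction on $j\le2L^{3/2}+1$ that, for every $t\le t_j$,
\begin{equation}\label{eq:ind}
|d-npq|\le L\xi\sigma\qquad\text{and}\qquad\PP(\delta_t>\sigma^{0.55}\text{ or }\Lambda_t>L^3)\le\eta_j .
\end{equation}
In this range $\eta_j\le e^{-L^3/2}$. The case $j=0$ is trivial, so assume \eqref{eq:ind} for $j$.

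Integrating the first bound gives $\log(1/q)=np^2\pm2L\xi\sqrt n\,p$. As $\log(1/q)\le L/2$, it follows that for $t\le t_j$,
\begin{equation}\label{eq:size}
\log(1/q)=np^2+o(1),\qquad\int_0^t\sigma=\sqrt n\,p\le\sqrt{0.6L},\qquad t\le\sqrt L\,n^{-\eps},\qquad\int_0^t\sigma^{0.55}=o(\xi).
\end{equation}
Let $\cG$ be the event that $\Lambda_{t_j}\le L^3$ and $\int_0^{t_j}\delta_s\,ds\le\xi/4$. We always have $\delta_s\le n$, and the set of $s\le t_j$ with $\delta_s>\sigma^{0.55}$ has expected measure at most $\eta_j$. So Markov's inequality gives $\PP(\neg\cG)\le2n^2\eta_j$.

\smallskip\noindent\emph{Step 1: correlations.}
Put $\bar q(t)=q(\min\{t,t_j\})$, $\bar p(t)=\int_0^t\bar q$ and $\bar\sigma=\sqrt n\,\bar q$. We claim that for all $t$, and all disjoint sets $A,B$ of pairs with $k=|A|+|B|\le n^{\eps/2}$,
\begin{equation}\label{eq:corr}
\PP(A\subseteq O_t,\ B\subseteq G_t,\ \cG)\le e^{k\xi}\,\bar q^{|A|}\,\bar p^{|B|} .
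\end{equation}
Let $E_t=\int_0^{\min\{t,t_j\}}(2\delta_s+k(\Lambda_s+4))\,ds$, which is at most $\xi$ on $\cG$. Put
\[
\rho_t(A,B)=\EE\bigl[e^{-kE_t};\,A\subseteq O_t,\,B\subseteq G_t\bigr].
\]
If $A\subseteq O_t$, then at least $|A|(2d-2\delta_t-k(\Lambda_t+4))$ open pairs conflict with some member of $A$. Hence
\[
\rho_t'(A,B)\le-2d|A|\mathbf 1_{\{t\le t_j\}}\rho_t(A,B)+\sum_{z\in B}\rho_t(A+z,B-z).
\]
The function $\bar q^{|A|}\bar p^{|B|}$ satisfies this relation with equality and has the same initial value. Induction on $|B|$ gives \eqref{eq:corr}.

\smallskip\noindent\emph{Step 2: crude bounds up to $t_{j+1}$.}
For $t\le t_{j+1}$ we have $\sqrt n\,\bar p\le\sqrt L$. Let $Z$ count the vertices joined to $a$ given vertices by open pairs and to $a'$ other given vertices by edges, where $a+a'\le3$. Put $\mu=n\bar q^a\bar p^{a'}$ and $m=\lfloor L^3\rfloor$. By \eqref{eq:corr} we have $\EE[\binom Zm;\cG]\le(2\mu)^m/m!$, and so
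\begin{equation}\label{eq:count}
\PP(Z\ge\max\{m,50\mu\},\ \cG)\le e^{-2m}.
\end{equation}
Thus for each $t\le t_{j+1}$, with probability at least $1-3n^2\eta_j$, all $u\ne v$ satisfy
\begin{equation}\label{eq:crude}
\Lambda\le L^3,\qquad Y_{u,v}\le50\sqrt L\,\bar\sigma,\qquad X_{uv}\le50\bar\sigma^2 .
\end{equation}
In particular $d\le51\sqrt L\,\bar\sigma$ by \eqref{eq:uv}, and hence $\sigma=(1-o(1))\bar\sigma$ on $[0,t_{j+1}]$.

\smallskip\noindent\emph{Step 3: eigenvalues up to $t_j$.}
Fix $t\le t_j$ and a vertex $u$. Put $Z=\operatorname{tr}\bA_u^{2\ell_*}$ and $m=\lceil n^{\eps/3}\rceil$. Let $\tilde Z$ be the same trace for the subgraph of $G_{n-1,p}$ induced by a binomial random set of density $q$. Expanding into closed walks and applying \eqref{eq:corr}, we get
\[
\EE[Z^m;\cG]\le e^{4\ell_*m\xi}\,\EE\tilde Z^m .
\]

The random set has size at most $(1+\xi)nq$, except with probability $e^{-\xi^2nq/3}$. By the matrix Bernstein inequality~\cite[Theorem~1.4]{Tropp}, the adjacency matrix of $G_{k,p}$ differs from its mean by at least $y$ in norm with probability at most $2k\exp(-y^2/(2kp+2y/3))$. Taking $y=\xi\sigma/2$ shows that, except with probability $\exp(-n^{0.45\eps})$,
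\[
\tilde Z\le z_0:=(npq+2\sqrt L\,\xi\sigma)^{2\ell_*}+n(\xi\sigma)^{2\ell_*}.
\]
Since always $\tilde Z\le n^{2\ell_*}$, we have $\EE\tilde Z^m\le2z_0^m$. By Markov's inequality, the probability that $\cG$ holds and $Z>e^{(4\ell_*+1)\xi}z_0$ is at most $2\exp(-n^{\eps/12})$.

If $Z\le e^{(4\ell_*+1)\xi}z_0$, then $Z\le(npq)^{2\ell_*}+\tO(\xi\sigma^{2\ell_*})$. The degrees of $G_t[O(u)]$ are the numbers $Y_{u,v}$ with $uv$ open. So if also $\delta_t\le\sigma^{0.55}$ and $O(u)\ne\emptyset$, the largest eigenvalue of $\bA_u$ is at least $npq-2L\xi\sigma$. Subtracting its contribution from $Z$ shows that all other eigenvalues have absolute value at most $\xi'\sigma$.

The conflict matrix is the sum of the matrices $\bA_u$, each placed on the open pairs at $u$, and each pair belongs to two of them. Hence, with probability at least $1-3n^2\eta_j$, we have $\lambda_{\min}(\bA_{G_t})\ge-2\xi'\sigma$ and $\beta(G_t)\le2d+6\xi'\sigma$.

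\smallskip\noindent\emph{Step 4: concentration up to $t_{j+1}$.}
We apply Theorem~\ref{thm:tbd} under $\PP^{uv}$ at a time $0<t\le t_{j+1}$. Deleting $uv$ from the conflict graph does not increase $\beta$. By Step~3, \eqref{eq:crude} and \eqref{eq:uv}, we may therefore take $\eta=6n^2\eta_j$, with $h=2d+6\xi'\sigma$ up to $t_j$ and $h=300\sqrt L\,\bar\sigma$ afterwards. Then $\int_s^th\le\log(q(s)/q(t))+o(1)$, and so
\begin{equation}\label{eq:K}
K\le2p/q\le2\sqrt L/\sigma .
\end{equation}

Let $f=Y_{u,v}$, and add an open pair $z\ne uv$. A vertex $w$ can enter $O(u)\cap\Gamma(v)$ only if $z=vw$ and $w\in O(u)\cap O(v)$. It can leave only if $z$ equals or conflicts with $uw$. If $z=uw'$, the vertices that leave lie in $\{w'\}\cup(\Gamma(w')\cap\Gamma(v))$, and if $u\notin z$ they lie in $z$. So under \eqref{eq:crude} we have $|D_zf|\le L^3+3$, and $D_zf\ne0$ for only $O(L\sigma^2)$ pairs $z$.

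Part (ii) of Theorem~\ref{thm:tbd} thus applies with $w=L^4\sqrt\sigma$ and $k=\lceil2L^3\rceil$. Except with probability $n^7\eta_j$, the variable $f$ is within $5L^7\sqrt\sigma$ of its median, and hence within $\sigma^{0.55}$ of its mean $d$. By \eqref{eq:uv}, \eqref{eq:crude} and a union bound over $u,v$, the second part of \eqref{eq:ind} holds for $j+1$.

\smallskip\noindent\emph{Step 5: the mean.}
Let $\rho(t)$ be the probability that $k\le2$ given pairs are open, under $\PP$ or $\PP^{uv}$. By Step~4, for $t\le t_{j+1}$,
\[
\rho'=-(2kd\pm5\sigma^{0.55})\rho+O(n^2\eta_{j+1}).
\]
Since $\int_0^{t_{j+1}}\sigma^{0.55}=o(\xi)$, this gives $\rho=(1+o(\xi))q^k$.

Now let $\rho$ refer to the pairs $uw,vw$ under $\PP^{uv}$, and put $\rho_1=\PP^{uv}(uw\in O_t,\,vw\in G_t)$. These two pairs never conflict, because $uv$ is never an edge. Hence
\[
\rho_1'=\rho-(2d\pm3\sigma^{0.55})\rho_1+O(n^2\eta_{j+1}),
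\]
which gives $\rho_1=(1+o(\xi))pq+O(n^2\eta_{j+1})$. As $d=(n-2)\rho_1$, the first part of \eqref{eq:ind} holds for $j+1$.

\smallskip
This completes the induction. Whenever $t_{j+1}<T$, the quantity $\sqrt n\,p$ grows by at least $1/(2L)$ between $t_j$ and $t_{j+1}$. By \eqref{eq:size} we therefore have $t_j=T$ for some $j\le2L^{3/2}+1$. The proposition follows from \eqref{eq:ind}, \eqref{eq:size} and Steps~3 and~5 for this $j$.
\end{proof}

\subsection{The hypergraph of open pairs}
Henceforth $p$ and $q$ without an argument are evaluated at $T$. Put $\Delta=2d(T)$ and $X=\EE^{uv}X_{uv}(T)$. Proposition~\ref{prop:main} gives
\begin{equation}\label{eq:par}
np^2=(\tfrac12-\eps)L+o(1),\qquad\Delta\sim2npq=n^{\eps+o(1)},\qquad X\sim nq^2\sim\frac{\Delta^2}{(2-4\eps)L}.
\end{equation}

We define a hypergraph $\cH$ on $O_T$, and call its vertices \emph{sites}. A triangle of $K_n$ with three open pairs gives a \emph{$3$-edge}. A triangle with two open pairs and one edge of $G_T$ gives a \emph{$2$-edge}. Two hyperedges share at most one site. Let $\cN[x]$ consist of the site $x$ and its neighbours in $\cH$.

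A \emph{walk} of length $\ell$ is a sequence $x_0,h_1,x_1,\dots,h_\ell,x_\ell$ in which $x_{i-1},x_i$ are distinct sites of the hyperedge $h_i$, and $h_{i+1}\ne h_i$. The \emph{$r$-ball} of $x$ consists of the hyperedges on walks of length at most $r$ from $x$. Cycles and cycle rank refer to the incidence graph of sites and hyperedges.

Let $P=\bA_{G_T}/\Delta$. Let $P_3$ be the matrix with entry $1/(2X)$ at each pair of distinct sites in a common $3$-edge, and $0$ elsewhere. Let $\bar P=\frac12\sum_u\Pi_u$, where $\Pi_u$ is the orthogonal projection onto the indicator vector of the open pairs at $u$. We call $G_T$ \emph{good} if:
\begin{itemize}
\item[(H1)] every site lies in $(1\pm\Delta^{-0.44})\Delta$ $2$-edges and in $(1\pm\Delta^{-0.44})X$ $3$-edges;
\item[(H2)] $\|P-\bar P\|_{2\to2}\le\sqrt{\xi'}$;
\item[(H3)] every $20R$-ball has cycle rank less than $1600$.
\end{itemize}
Let $Q=|O_T|$, and let $Q'$ be the number of sites whose $20R$-ball contains a cycle.

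\begin{proposition}\label{prop:good}
The graph $G_T$ is good with probability at least $1-n^{-8}$, and $\EE Q'=O(n^{1.1})$.
\end{proposition}

\begin{proof}
We use the preceding proof with $t_j=T$. The first half of (H1) follows from Proposition~\ref{prop:main}(c).

For the second half, repeat Step~4 with $f=X_{uv}$ at time $T$. Since $npq^2\le1$, by \eqref{eq:count} we may assume that every set $O(u)\cap O(v)\cap\Gamma(w')$ has size at most $L^3$. Then $|D_zf|\le L^3+2$, and $D_zf\ne0$ for only $O(\sqrt L\,\sigma^3)$ pairs $z$. So we can take $w=L^4\sigma$, and we obtain $X_{uv}=X\pm11L^7\sigma$ for all open $uv$.

For (H2), the constant unit vector $\mathbf e$ satisfies $\|\bA_u\mathbf e-d\mathbf e\|\le\delta_T$. By Proposition~\ref{prop:main}(c) it is therefore within $O(\delta_T/d)$ of a top eigenvector, whose eigenvalue is $d\pm\delta_T$. Hence $\|\bA_u-d\,\Pi_u\|=O(\xi'\sigma)$. Summing over $u$ gives (H2), since each site lies in two stars.

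Suppose that the $20R$-ball of $x$ has cycle rank at least $J$, where $J\in\{1,1600\}$. Then it contains a connected subhypergraph through $x$ with cycle rank at least $J$ and with $m\le J(40R+1)$ hyperedges. Order the corresponding $m$ triangles so that each shares a pair with an earlier one. Order their $v$ vertices by first appearance.

In the union of these triangles, the $i$-th vertex has $2+j_i$ earlier neighbours for $i\ge3$, where $j_i\ge0$. Put $j=\sum_ij_i$. The union has $e=2v-3+j$ pairs, and
\[
m\le\sum_i\binom{2+j_i}2\le v-2+2j^2 .
\]
The incidence graph of these triangles and pairs has cycle rank $2m-e+1\le4j^2$, so $j\ge\sqrt J/2$.

By \eqref{eq:corr}, the expected number of such configurations on $\cG$ is at most a bounded sum of terms
\[
O\bigl(n^vn^{-(1/2-\eps)e}\bigr)=O\bigl(n^{1.6-j/2}\bigr),
\]
where we used that $\eps e\le0.1$ for small $\eps$. The case $J=1$ bounds $\EE Q'$, and the case $J=1600$ gives (H3).
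\end{proof}

\section{The final phase}\label{sec:final}
Fix a good graph $G_T$. The rest of the process can be generated as follows. Give the sites independent uniform \emph{clocks} $\theta_x\in[0,1]$. \emph{Accept} $x$ unless, for some hyperedge $h\ni x$, all sites of $h-x$ are accepted and have earlier clocks. If $I_x$ indicates that $x$ is accepted, then $M_n=e(G_T)+\sum_xI_x$.

In this section probabilities refer to the clocks. The letter $C$ denotes absolute constants, independent of $R$ and $\eps$, which may change from line to line. Note that $|\cN[x]|\le\Delta^2/2$ by \eqref{eq:par}. Our aim is the following.

\begin{proposition}\label{prop:final}
Uniformly over good $G_T$, we have
\[
\Var(M_n\mid G_T)=(1+o(1))\frac Q{Nq}\,\nu_n+O(Q'\Delta^C).
\]
For each fixed $k\ge3$, the $k$-th conditional cumulant of $M_n$ is $O(n^2\Delta^{Ck})$.
\end{proposition}

\subsection{The process on a tree}
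Let $\cT_x$ be the universal cover of $\cH$ rooted at $x$, with projection $\pi$. Its sites correspond to the walks from $x$. For $h\ni x$, let $\cT_{x,h}$ be $\cT_x$ without the branch that starts with $h$. We use the index $i$ for either $x$ or $(x,h)$.

Run the same rule on $\cT_i$ with independent clocks. The expected number of walks of length $\ell$ from a site along which the clocks are monotone is at most $2\Delta^{2\ell}/\ell!$. A decision depends only on clocks along and next to decreasing walks. So the rule is well defined, and the sums over sites below converge absolutely. We define:
\begin{itemize}
\item $b_i(\theta)$, the probability that the root is accepted and has clock at most $\theta$, and $a_i=b_i'$;
\item $\psi_i(\theta)$, the sum over all sites $y$ of the covariance of this event with $I_y$;
\item $\varphi_i(\theta)=\EE(F_i\mid\text{the root is accepted and has clock }\theta)$, where $F_i=\sum_y(I_y-I_y^0)$ and $I^0$ refers to the process in which the root is never accepted.
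\end{itemize}
For a hyperedge $g$ at the root $x$, put $B_g=\prod_{y\in g-x}b_{y,g}$, and let $B_{g,y}$ be the same product without the factor for $y$. With $g$ ranging over the hyperedges at the root of $\cT_i$, and $y$ over $g-x$, we have
\begin{align}
a_i&=\prod_g(1-B_g),\label{eq:a}\\
\varphi_i(\theta)&=1-\sum_g\frac1{1-B_g(\theta)}\sum_y\int_\theta^1a_{y,g}\,\varphi_{y,g}\,B_{g,y},\label{eq:phi}\\
\psi_i'&=a_i\Bigl(\varphi_i-\int_0^1a_i\varphi_i-\sum_g\frac1{1-B_g}\sum_y\psi_{y,g}\,B_{g,y}\Bigr).\label{eq:psi}
\end{align}

To see this, note that in the process $I^0$ the trees $\cT_{y,g}$ evolve independently. A root with clock $\theta$ is accepted exactly when no set $g-x$ is fully accepted before $\theta$ in that process, which gives \eqref{eq:a}.

Accepting the root changes the branch $g$ only if $g-x$ would have become fully accepted later. In that case its last site $y$ is now rejected, and the count changes by $-F_{y,g}$. This gives \eqref{eq:phi}.

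For \eqref{eq:psi}, split $\sum_yI_y$ as $F_i+\sum_yI_y^0$. The covariance with $F_i$ is $\int_0^\theta a_i\varphi_i-b_i(\theta)\int_0^1a_i\varphi_i$. The covariance with $\sum_yI^0_y$ is computed from the independence of the trees $\cT_{y,g}$, and its derivative is the last term of \eqref{eq:psi}.

We compare these equations with their homogeneous version. Define $a$, $b$, $\gamma$ and $\bar a$ by
\[
b(0)=0,\qquad b'=a=\exp(-\Delta b-Xb^2),\qquad\gamma=2Xb/\Delta,\qquad\bar a(\theta)=\frac1{1+\Delta\theta}.
\]
Then $(1/a)'=\Delta(1+\gamma)$. Hence $a\le\bar a$ and $\Delta b\le\log(1+\Delta)$, and \eqref{eq:par} gives $0\le\gamma\le2\eps$. We use $\lambda=\Delta b(\theta)$ as a time variable.

\begin{lemma}[`Stability']\label{lem:stab}
Let $\lambda_0\le\log(1+\Delta)$, and let $\zeta:[0,\lambda_0]\to\mathbb R^{O_T}$ and $\gamma:[0,\lambda_0]\to[0,2\eps]$ be continuous. Suppose that for all $\lambda\le\lambda_0$,
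\[
\Bigl\|\zeta(\lambda)+\int_0^\lambda(P+\gamma P_3)\zeta\Bigr\|_\infty\le\varrho .
\]
Then $\|\zeta(\lambda)\|_\infty\le\varrho\Delta^{0.02}$ for all $\lambda\le\lambda_0$.
\end{lemma}

\begin{proof}
Write $\bar P=UV$, where $V$ averages over the open pairs at a vertex and $U$ averages over the two ends of a pair. Then $VU=(I+S)/2$ for a stochastic matrix $S$, so $\|e^{-sVU}\|_{\infty\to\infty}\le1$. The identity
\[
e^{-\lambda\bar P}=I-U\int_0^\lambda e^{-sVU}ds\,V
\]
shows that $e^{-\lambda\bar P}$ has norm at most $1+\lambda$ on $\ell^\infty$. By symmetry and Riesz--Thorin interpolation, the same holds on $\ell^k$ for $k=\lceil1000/\eps\rceil$. Interpolating between (H2) and $\|P-\bar P\|_{\infty\to\infty}\le3$ gives $\|P-\bar P\|_{k\to k}=o(1)$. Thus $P-\bar P+\gamma P_3$ has norm at most $3\eps$ on $\ell^k$.

Put $y(\lambda)=-\int_0^\lambda(P+\gamma P_3)\zeta$, so that $\|\zeta-y\|_\infty\le\varrho$. Variation of constants gives
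\[
\|y(\lambda)\|_k\le\int_0^\lambda(1+\lambda-s)\bigl(3\eps\|y(s)\|_k+2\varrho n^{2/k}\bigr)ds .
\]
Since $3\eps\int_0^\infty(1+s)e^{-3\sqrt\eps s}ds\le1/2$, it follows that
\[
\sup_\lambda e^{-3\sqrt\eps\lambda}\|y(\lambda)\|_k=O(L^2\varrho n^{2/k}).
\]
As $\|y\|_\infty\le\|y\|_k$ and $\eps$ is small, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:tree}
For all $i$ we have $a_i=(1\pm\Delta^{-0.4})a$ and $b_i=(1\pm\Delta^{-0.4})b$. For all sites $x$ we have $\psi_x(1)=(1+o(1))\nu_n/(Nq)$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:stab} three times. Each time we assume a weak bound on an initial interval and deduce a stronger one, so by continuity the bound holds throughout. The matrices act on vectors indexed by sites.

First put $\zeta_i=\Delta(b_i-b)$, and assume $|\zeta_i|\le\Delta^{-0.3}$ for all $i$. Every $B_g$ is then $\tO(1/\Delta)$. So $a_{x,h}=(1+\tO(1/\Delta))a_x$ and $\zeta_{x,h}=\zeta_x+\tO(1/\Delta)$. Taking logarithms in \eqref{eq:a} and using (H1), we get
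\[
\frac{d\zeta_x}{d\lambda}=\frac{a_x}a-1=-((P+\gamma P_3)\zeta)_x+\tO(\Delta^{-0.44}).
\]
Lemma~\ref{lem:stab} gives $|\zeta_i|\le\Delta^{-0.41}$. The last display then gives the estimate for $a_i$, and integrating it gives the estimate for $b_i$.

Next put $\varphi(\theta)=a(1)/a(\theta)\in(0,1]$. It satisfies $\varphi(\theta)=1-\int(1+\gamma)\varphi\,d\lambda$, where the integral is over the clock times $[\theta,1]$. Work backwards from $\theta=1$, and assume $|\varphi_i|\le2$. By \eqref{eq:phi} we have $\varphi_{x,h}=\varphi_x+\tO(1/\Delta)$ and
\[
\varphi_x(\theta)=1-\int\bigl((P+\gamma P_3)(\varphi_y)_y\bigr)_x\,d\lambda+\tO(\Delta^{-0.4}).
\]
The row sums of $P+\gamma P_3$ are $1+\gamma+O(\Delta^{-0.44})$. So Lemma~\ref{lem:stab}, with time reversed, gives $|\varphi_i-\varphi|\le\Delta^{-0.37}$.

Finally put $\chi_i=\Delta\psi_i$. Let $\chi$ solve $d\chi/d\lambda=\varphi-(1+\gamma)\chi$ with $\chi(0)=0$, so that $0\le\chi\le1$. Assume $|\chi_i|\le2$. By \eqref{eq:psi}, for $i=x$ and for $i=(x,h)$,
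\[
\frac{d\chi_i}{d\lambda}=\varphi-\bigl((P+\gamma P_3)(\chi_{y})_y\bigr)_x+\tO(\Delta^{-0.37}).
\]
Here we replaced $\chi_{y,g}$ by $\chi_y$, which is allowed because \eqref{eq:psi} shows that they differ by $\tO(\Delta^{-0.37})$. Lemma~\ref{lem:stab} gives $|\chi_i-\chi|\le\Delta^{-0.34}$.

It remains to evaluate $\chi$ at $\theta=1$. In the variable $\theta$ we have $(\chi/a)'=\Delta\varphi$, so
\[
\chi(1)=\Delta\,a(1)^2\int_0^1\frac{d\theta}{a(\theta)} .
\]
Since $b(1)-b(\theta)\le\Delta^{-1}\log(1/\theta)$, we have $\gamma(\theta)=\gamma(1)-O(\log(1/\theta)/L)$. Hence $1/a(\theta)=\Delta(1+\gamma(1))\theta+o(\Delta)$ uniformly in $\theta$, and $\chi(1)\sim1/(2+2\gamma(1))$.

Put $p_\infty=p+qb(1)$. By \eqref{eq:par} we have $p_\infty\sim p(1+\gamma(1))$ and
\[
np_\infty^2\sim np^2+\Delta b(1)+Xb(1)^2=np^2+\log(1/a(1))\sim L/2 .
\]
Therefore $Nq\,\psi_x(1)\sim Nq\,\chi(1)/\Delta\sim N/(4np_\infty)\sim\nu_n$.
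\end{proof}

\subsection{Deciding one site}
For $h\ni x$ put $\theta_{h,x}=\max_{y\in h-x}\theta_y$. The following recursive procedure computes $I_x$, in $\cH$ or in a tree.

To \emph{examine} $x$, read the clocks of $\cN[x]$. List the hyperedges $h\ni x$ with $\theta_{h,x}<\theta_x$ in increasing order of their times $\theta_{h,x}$, and test them in turn. At the first successful test, reject $x$ and stop. If no test succeeds, accept $x$.

To \emph{test} $h$ from $x$, examine the sites of $h-x$. If there are two, merge their lists in increasing order of time, breaking ties by a fixed order on $O_T$, and abandon both examinations as soon as one site is rejected. The test succeeds if all sites of $h-x$ are accepted.

Let $\cR(x)$ be the set of sites whose clocks are read when $x$ is examined. Changing clocks outside $\cR(x)$ changes neither $\cR(x)$ nor $I_x$.

Call $x$ \emph{alive at $s$} if $s\le\theta_x$ and there is no $h\ni x$ with $h-x$ fully accepted and $\theta_{h,x}<s$. For a walk $x_0,h_1,\dots,x_\ell$ put $s_i=\theta_{h_i,x_{i-1}}$, and let $x_i'$ be the \emph{third site} of $h_i$ when $h_i$ is a $3$-edge. The walk is \emph{active} if
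\begin{itemize}
\item $x_{i-1}$ is alive at $s_i$ for $1\le i\le\ell$, and
\item each third site $x_i'$ with $i<\ell$ is alive at $\min\{s_{i+1},\theta_{x_i'}\}$.
\end{itemize}
In that case $\theta_{x_0}>s_1\ge\theta_{x_1}>s_2\ge\cdots$, and every subwalk is active. By construction, each site of $\cR(x)$ lies in $\cN[x_\ell]$ for some active walk starting at $x$.

A set $A$ of sites has \emph{property} (S) if, for all times $s_x\le\theta_x$ determined by the clocks of $A$,
\begin{equation}\tag{S}
\PP(\text{each $x\in A$ is alive at $s_x$}\mid\text{clocks of }A)\le\prod_{x\in A}2\bar a(s_x).
\end{equation}

A \emph{pruned tree} is a tree $\cT_x$ in which some branches at the root may be removed and the clock of the root may be fixed. In a pruned tree, every finite set $A$ avoiding the root has property (S). Indeed, at each site of $A$, discard the branches that contain the root or another site of $A$. At most $2|A|$ branches are discarded in total, and the remaining ones are disjoint. Since every $B_g$ is $o(1)$, property (S) follows from \eqref{eq:a} and Lemma~\ref{lem:tree}.

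A walk is \emph{proper} if $x_0,\dots,x_\ell$ are distinct and none of them is one of its third sites. All walks in a tree are proper. For a proper walk $W$ of length $\ell$ with $m$ distinct third sites, put
\begin{equation}\label{eq:w}
w(W)=\frac{(C\log\Delta)^\ell}{\ell!}\cdot\Delta^{-\ell}\Bigl(\frac{\log\Delta}\Delta\Bigr)^m .
\end{equation}

Consider the proper walks of length $\ell$ with a given first site, or with a given last site. In $\cH$, assume $\ell\le\Delta/2$. Then
\begin{equation}\label{eq:sum}
\sum_W\Delta^{-\ell}(\log\Delta/\Delta)^m\le2^\ell .
\end{equation}
Indeed, at each step the $2$-edges contribute $1+o(1)$, and the $3$-edges with a new third site contribute at most $2\eps$, by (H1) and \eqref{eq:par}. The $3$-edges with an old third site contribute at most $\ell/\Delta$, and they do not occur in a tree.

\begin{lemma}\label{lem:active}
Let $W_1,\dots,W_k$ be proper walks whose sets of sites, third sites included, are disjoint and have a union with property (S). Then all of them are active with probability at most $\prod_j\Delta^3w(W_j)$.
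\end{lemma}

\begin{proof}
Condition on the clocks of these sites and apply (S). The resulting bound is a product over the walks, so we integrate it for one walk. If a third site occurs several times, then $s_i=\theta_{x_i}$ at each occurrence $h_i$ but the last. We treat those $h_i$ as $2$-edges.

Fix $s_1>\dots>s_\ell$. The site $x_{i-1}$ contributes $2\bar a(s_i)$. In a remaining $3$-edge $h_i$ with $i<\ell$, one of $\theta_{x_i},\theta_{x_i'}$ equals $s_i$, and we integrate over the other. This contributes at most
\[
\int_0^{s_i}2\bar a(\min\{s_{i+1},\theta\})\,d\theta+2s_i\bar a(s_{i+1})\le\frac{4\log\Delta}\Delta\cdot\frac{\bar a(s_{i+1})}{\bar a(s_i)} .
\]
The ratios $\bar a(s_{i+1})/\bar a(s_i)$ are at least one, and their product over all $i$ is at most $1+\Delta$. The sites $x_\ell$ and $x_\ell'$ contribute $O(1)$. Finally, the integral of $\prod_i\bar a(s_i)$ over $s_1>\dots>s_\ell$ equals $(\Delta^{-1}\log(1+\Delta))^\ell/\ell!$. Multiplying these bounds gives the lemma.
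\end{proof}

\subsection{From the tree to the hypergraph}
Take two independent families of clocks. Two sites are \emph{linked} if they are neighbours, or are the ends of a walk that is active for one of the two families. In a pruned tree, let $\cB$ be the set of sites within seven links of the root.

\begin{lemma}\label{lem:coll}
In a pruned tree the following hold.
\begin{itemize}
\item[(i)] $\EE|\cB|^2\le\Delta^C$.
\item[(ii)] For a site $z$ of $\cH$ and $r\le20R$, the set $\cB$ contains a lift of $z$ of depth at least $r$ with probability at most $\Delta^{C-r}$.
\item[(iii)] If $\pi$ is injective on the sites of depth at most $10R$, then it is injective on $\cB$ with probability at least $1-\Delta^{C-R}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v,v'$ be sites with last common ancestor $y$. Let $W_0,W_1,W_2$ be the walks from the root to $y$, from $y$ to $v$, and from $y$ to $v'$. If $v,v'\in\cB$, then each of these walks is covered by at most seven links. Delete an absolutely bounded number of hyperedges, including those at the root, at $y$ and at the ends of the links. What remains is a union of at most $21$ disjoint walks, each active in one direction for one family.

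Apply Lemma~\ref{lem:active}, and sum over the positions of the cuts, the directions and the families. Each deleted hyperedge costs a factor of at most $\Delta^2$. Merging the factorials, and summing over the cuts, only enlarges the constants in the resulting bound and in \eqref{eq:w}. Thus
\begin{equation}\label{eq:Y}
\PP(v,v'\in\cB)\le\Delta^Cw(W_0)w(W_1)w(W_2).
\end{equation}
By \eqref{eq:sum}, the walks from any site have total weight at most $\Delta^C$. This gives (i).

By (H3), only $O(1)$ walks of length $r\le20R$ join two given sites of $\cH$. Indeed, such a walk is determined by the sequence of incidences that it uses outside a spanning tree of the ball. Splitting off the last $r$ steps, we see that the walks of length at least $r$ from a given site to the lifts of $z$ have total weight at most $\Delta^{C-r}$. This gives (ii).

For (iii), sum \eqref{eq:Y} over $v\ne v'$ with $\pi v=\pi v'$. The terms in which $W_1$ or $W_2$ has length at least $R$ contribute at most $\Delta^{C-R}$, by the previous paragraph. In the other terms, $\pi y$ lies within distance $R$ of a cycle of length at most $2R$ in its $R$-ball, and $y$ has depth at least $9R$. A $10R$-ball contains $O(1)$ cycles by (H3), so only $O(\Delta^{2R})$ such sites lie within distance $9R$ of any given site. Splitting off the last $9R$ steps of $W_0$ shows that these terms contribute at most $\Delta^{C-7R}$.
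\end{proof}

We can also give each site of $\cT_x$ the clock of its projection. With these \emph{lifted} clocks, every site receives the same decision as its projection, and examinations project to examinations. A procedure that reads clocks one at a time has the same law under lifted and independent clocks, until it first reads two sites with the same projection.

\begin{lemma}\label{lem:S}
Every set $A$ of at most $L^2$ sites of $\cH$ has property (S).
\end{lemma}

\begin{proof}
Condition on the clocks of $A$. For $x\in A$, prune $\cT_x$ by removing the branch of a hyperedge $h\ni x$ in either of two cases:
\begin{itemize}
\item $h$ starts a walk of length at most $20R$ that ends in $A$;
\item $h$ is not a bridge to an acyclic part of the $10R$-ball of $x$.
\end{itemize}
By (H3) only $O(L^2)$ branches are removed, and $\pi$ is injective up to depth $10R$ in the pruned tree.

Let $Z_x$ be the projection of the sites of depth at most $R$ in this tree, so that $|Z_x|\le\Delta^{2R}$. For $x'\in A-x$, every lift of a site of $Z_{x'}$ in the pruned tree of $x$ has depth more than $19R$. Otherwise, concatenating the two walks and cancelling backtracks would give a walk of length at most $20R$ between $x$ and $x'$ that leaves one of them through a retained hyperedge.

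By Lemma~\ref{lem:coll}(i) we can choose $S=\Delta^C$ with $\PP(|\cB|>S)\le\Delta^{-2}$. For each $x\in A$ in turn, examine the root of its pruned tree using lifted clocks. Abort this run just before it would read a new site in any of the following cases:
\begin{itemize}
\item the projection of the site has already been read, in this run or an earlier one;
\item the projection lies in $Z_{x'}$ for some $x'\in A-x$;
\item the run has already read $S$ sites.
\end{itemize}
Given the earlier runs, the current run therefore sees independent uniform clocks away from its root. The earlier runs read at most $L^2S$ sites, none of which lies in $Z_x$. By Lemma~\ref{lem:coll}, the current run aborts with conditional probability at most
\[
\Delta^{-2}+\Delta^{C-R}+L^2S\Delta^{C-R}+L^2\Delta^{2R}\Delta^{C-19R}\le2\Delta^{-2},
\]
since $R$ is large.

If the run finds a successful test of time less than $s_x$, then $x$ is not alive at $s_x$ in $\cH$. With independent clocks and no aborting, it finds no such test with probability $\prod_g(1-B_g(s_x))$, where $g$ ranges over the retained hyperedges. This product is $(1+o(1))a(s_x)$ by Lemma~\ref{lem:tree}. Since $(1+o(1))a(s_x)+2\Delta^{-2}\le2\bar a(s_x)$, property (S) follows.
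\end{proof}

\begin{lemma}\label{lem:cone}
With probability $1-n^{-\omega(1)}$, every set $\cR(z)$ in $\cH$ has at most $\Delta^C$ sites, and every site belongs to at most $\Delta^C$ of these sets.
\end{lemma}

\begin{proof}
A shortest active walk between two given sites is proper. Indeed, the clocks decrease along it, so the only possible failure is $x_i'=x_j$ with $j>i$. In that case, passing from $h_i$ directly to $x_j$ gives a shorter active walk.

By Lemmas~\ref{lem:active} and~\ref{lem:S} and \eqref{eq:sum}, with probability $1-n^{-\omega(1)}$ no proper active walk has length $\lceil L^{3/2}\rceil$. Let $D(x)$ be the set of sites joined to $x$, in either direction, by a proper active walk shorter than this. It suffices to prove that $\EE|D(x)|^k\le\Delta^{Ck}$ for each fixed $k$, and then to apply Markov's inequality.

Given $y_1,\dots,y_k\in D(x)$, start with $U=\{x\}$ and treat the $y_j$ in turn. If $y_j\in U$, do nothing. Otherwise follow the walk from $y_j$ towards $x$, and stop just before the first hyperedge that meets $U$. This gives a proper active walk that avoids $U$, with one end at $y_j$ and the other adjacent to $U$. Add its sites to $U$.

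The resulting walks are disjoint, and $|U|\le L^2$ throughout. Sum the bound of Lemma~\ref{lem:active} over all such sequences of walks. By \eqref{eq:sum}, each $j$ contributes a factor of at most $L^2\Delta^C$, as required.
\end{proof}

\subsection{Variance and cumulants}
\begin{proof}[Proof of Proposition~\ref{prop:final}]
Take $k\ge2$ independent families of clocks. Let $\cR^*(z)$ be the union of the $k$ sets $\cR(z)$, and put
\[
\hat I_z=\sum_{j=1}^ke^{2\pi\mathrm ij/k}I_z^{(j)} .
\]
The joint cumulants of the $\hat I_z$ of order less than $k$ vanish. Hence we have the known formula~\cite{Good}
\begin{equation}\label{eq:cum}
\kappa(I_{z_1},\dots,I_{z_k})=\frac1k\,\EE\prod_{j=1}^k\hat I_{z_j}.
\end{equation}

Only outcomes in which the intersection graph of $\cR^*(z_1),\dots,\cR^*(z_k)$ is connected contribute to \eqref{eq:cum}. Indeed, fix the values of these sets, and suppose that their intersection graph has a component $J$ with $|J|<k$. Shift the $k$ families cyclically on $\bigcup_{j\in J}\cR^*(z_j)$. This preserves the measure and all the sets, but it multiplies the product by $e^{\pm2\pi\mathrm i|J|/k}\ne1$.

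By Lemma~\ref{lem:cone}, the expected number of connected $k$-tuples is $O(n^2\Delta^{Ck})$. This proves the claim about cumulants.

For the variance take $k=2$, and write $I,I'$ for the two outcomes. For a site $z$ put
\[
\cZ=\{y:\cR^*(y)\cap\cR^*(z)\ne\emptyset\},\qquad\Theta=\tfrac12(I_z-I_z')\sum_{y\in\cZ}(I_y-I_y').
\]
By the preceding argument, $\EE\Theta$ equals $\Cov(I_z,M_n)$ in $\cH$, and it equals $\psi_z(1)$ in $\cT_z$. In both settings $\EE\Theta^2\le\Delta^C$, by Lemma~\ref{lem:cone} and Lemma~\ref{lem:coll}(i) respectively.

The set $\cZ$ is connected. To see this, note that it contains the connected set $\cR^*(z)$. Moreover, if $v\in\cR(y)$, then either $v\in\cN[y]$, or $v\in\cR(y')$ for a neighbour $y'$ of $y$ with an earlier clock.

So $\Theta$ can be computed by examining $z$ for both families, and then repeatedly doing the same for all neighbours of the sites found to lie in $\cZ$. This procedure reads only sites within seven links of $z$.

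Suppose that the $20R$-ball of $z$ is acyclic. Run the procedure on $\cT_z$, once with independent clocks and once with lifted clocks. By Lemma~\ref{lem:coll}(iii), the two runs can be coupled so that, except with probability $\Delta^{C-R}$, they agree and $\pi$ is injective on the sites read. In that case the lifted run is a copy of the run in $\cH$. By the Cauchy--Schwarz inequality,
\[
|\Cov(I_z,M_n)-\psi_z(1)|\le\Delta^{C-R/2}=o(1/\Delta).
\]
For each of the other $Q'$ sites we use $|\Cov(I_z,M_n)|\le\Delta^C$. Now sum over $z$ and apply Lemma~\ref{lem:tree}, noting that $\nu_n/(Nq)=\Theta(1/\Delta)$.
\end{proof}

\section{Fluctuations of the final graph}\label{sec:end}
\begin{proof}[Proof of Theorem~\ref{thm:clt}]
By Proposition~\ref{prop:main}(b), we have $\EE Q\sim Nq$ and $Q/(Nq)\to1$ in probability. Propositions~\ref{prop:good} and~\ref{prop:final} then give
\begin{equation}\label{eq:cond}
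\EE\Var(M_n\mid G_T)=(1+o(1))\nu_n,
\end{equation}
and also $\Var(M_n\mid G_T)/\nu_n\to1$ in probability.

For good $G_T$, the $k$-th conditional cumulant is $o(\nu_n^{k/2})$ for every $k\ge3$, because $\eps$ is small. Let $V(G)$ be the expected final number of edges of the process started from $G$. By the method of moments, $(M_n-V(G_T))/\sqrt{\nu_n}$ converges to a standard normal variable. Since
\[
\Var M_n=\Var V(G_T)+\EE\Var(M_n\mid G_T),
\]
it remains to prove that $\Var V(G_T)=o(\nu_n)$.

Apply Lemma~\ref{lem:energy} with $f=V$ and $t=T$. Here $V_s=V$ for all $s$, so $\Var V(G_s)=\int_0^s\cE$. Let $T'<T$ be the time defined like $T$, but with $2\eps$ in place of $\eps$. Choosing $\eps$ small enough, \eqref{eq:cond} holds for both $T$ and $T'$. Hence
\[
\int_{T'}^T\cE=\EE\Var(M_n\mid G_{T'})-\EE\Var(M_n\mid G_T)=o(\nu_n).
\]

By Proposition~\ref{prop:main}(c) we may take $h=2d+6\xi'\sigma$ and $\eta=e^{-L^2}$. So for $s\le s'\le T$, Lemma~\ref{lem:energy} gives
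\[
q(s')\,\cE(s)\le2q(s)\bigl(\cE(s')+1\bigr).
\]
Integrating over $s\in[0,T']$ and $s'\in[T',T]$, we obtain
\[
\bigl(p(T)-p(T')\bigr)\int_0^{T'}\cE\le2p(T')\Bigl(\int_{T'}^T\cE+1\Bigr).
\]
By \eqref{eq:par}, the ratio $p(T)/p(T')$ tends to $\sqrt{(1-2\eps)/(1-4\eps)}>1$. Therefore $\int_0^{T'}\cE=o(\nu_n)$, and so $\Var V(G_T)=\int_0^T\cE=o(\nu_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
We may assume that $\sum_zc_z^2=1$, so that $f$ takes values in an interval of length at most $\sqrt N$. Let $F(G)$ be the expectation of $f(G_\infty)$ for the process started from $G$.

Fix a good $G_T$, and put $S_x=\sum_{z:\,x\in\cR(z)}c_z$. Any change of the clock $\theta_x$ alters $f(G_\infty)$ by at most $S_x$. Setting $\theta_x=0$ gives the process started from $G_T+x$. Thus $\sum_xD_xF(G_T)^2$ is at most $\EE(\sum_xS_x^2\mid G_T)$. By the Efron--Stein inequality, so is $\Var(f(G_\infty)\mid G_T)$. Lemma~\ref{lem:cone} and the Cauchy--Schwarz inequality give
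\[
\EE\Bigl(\sum_xS_x^2\Bigm|G_T\Bigr)\le\Delta^C\sum_{z\in O_T}c_z^2+n^{-\omega(1)} .
\]
By Proposition~\ref{prop:main}(b), the right-hand side has expectation at most $2q\Delta^C$.

Graphs $G_T$ that are not good contribute at most $N^2n^{-8}$ to the expectations of $\sum_xD_xF(G_T)^2$ and of $\Var(f(G_\infty)\mid G_T)$. Now apply Theorem~\ref{thm:tbd}(i) to $F$ at time $T$, where $K\le1$ by \eqref{eq:K}. Adding the expected conditional variance gives
\[
\Var f(G_\infty)\le5q\Delta^C\le n^{-1/2+C\eps}.
\]
Since $C$ is absolute and $\eps$ is arbitrarily small, the theorem follows.
\end{proof}

\end{document}
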